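\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\J}{\mathfrak J}
\newcommand{\Hess}{\mathrm{Hess}}

\begin{document}
\title{Submanifolds of total absolute curvature three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed manifold which is not homeomorphic to a sphere has an
immersion of total absolute curvature three only if it is one of the four
classical projective planes. In particular, no exotic Eells--Kuiper manifold
can be immersed tightly. More generally, we determine the convex hulls of all
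tight $(k-1)$-connected $2k$-manifolds, $k\ge2$, of codimension at least three.
\end{abstract}

\section{Introduction and main results}

In 1957, Chern and Lashof \cite{CL} began the study of the {\it total absolute
curvature} $\tau(f)$ of an immersion $f$ of a closed connected manifold $M$
into a Euclidean space. It is the mean number of critical points of the height
functions of $f$. Hence it is at least the sum of the $\mathbb Z_2$-Betti
numbers of $M$, and $f$ is called {\it tight} when the two numbers agree.
They showed that $\tau(f)=2$ characterizes convex hypersurfaces, and that
$M$ is homeomorphic to a sphere whenever $\tau(f)<3$.

The value $3$ is attained by the projective planes. Let $\F$ be
$\R,\C,\mathbb H$ or $\mathbb O$, put $k=\dim_\R\F$, and let $\J$ be the space
of Hermitian $3\times3$ matrices over $\F$. The {\it standard embedding}
$$
\F P^2=\{p\in\J \mid p^2=p,\ \mathrm{tr}\,p=1\}\subset\E^{3k+2}
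$$
is tight (see \cite{Tai}). Conversely, if $\tau(f)=3$ and $M$ is not
homeomorphic to a sphere, then $M$ has a Morse function with three critical
points. Eells and Kuiper \cite{EK} proved that such a manifold has the
cohomology ring of some $\F P^2$. They also found that in dimensions $8$ and
$16$ there are infinitely many of them besides $\mathbb HP^2$ and
$\mathbb OP^2$ (see \cite{KS} for the complete list). These {\it exotic}
manifolds have immersions with $\tau$ arbitrarily close to $3$ (see \cite{CR}).
This leads to the problem underlying \cite{EK} and Kuiper's study
\cite{K80} of submanifolds of geometrical class three.

\bigskip
\noindent
{\bf Problem.}\ Which manifolds other than spheres have an immersion with
$\tau=3$? Can an exotic Eells--Kuiper manifold be immersed tightly?
\bigskip

The answer is known in the highest possible codimension. An immersion is
{\it substantial} if its image lies in no hyperplane.

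\begin{thm}[Kuiper \cite{K62,K70,K80}, Niebergall--Thorbergsson \cite{NT}]
Let $f$ be a tight substantial immersion of a closed $(k-1)$-connected
$2k$-manifold with codimension $l\ge3$. Then $k\in\{1,2,4,8\}$ and $l\le k+2$.
If $l=k+2$, then $f$ is projectively equivalent to a standard embedding.
\end{thm}

In lower codimension, Thorbergsson \cite{Th} obtained topological
restrictions, and Niebergall \cite{N} studied analytic immersions of
codimension two. We solve the problem with no assumption on the codimension.

\begin{thm}\label{thm:three}
Let $M$ be a closed connected manifold which is not homeomorphic to a sphere.
Then $M$ has a smooth immersion with $\tau=3$ if and only if it is
diffeomorphic to $\R P^2$, $\C P^2$, $\mathbb HP^2$ or $\mathbb OP^2$.
\end{thm}

The essential case is codimension $k+1$, where tight immersions are no longer
rigid. The model is the projection of the standard embedding along
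$\mathrm{diag}(1,1,-2)$, that is, the tight embedding
$$
\iota:\F P^2\to\E^{3k+1},\qquad
\iota(p)=(p_{11}-p_{22},\,p_{12},\,p_{13},\,p_{23}).
$$
Put $\Omega=\{p\in\F P^2\mid p_{33}<2/3\}$, which is the complement of a closed
ball. We deduce Theorem \ref{thm:three} from the fact that every example
contains $\iota(\Omega)$, whatever its middle Betti number is.

\begin{thm}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $2k\ge4$ with
$H_i(M;\mathbb Z_2)=0$ for $0<i<k$. Let $f:M\to\E^{2k+l}$ be a tight
substantial smooth immersion with $l\ge3$. Then $k\in\{2,4,8\}$, and after a
projective transformation one of the following holds:\newline
$\mathrm{(i)}$\ $l=k+2$, $M=\F P^2$ and $f$ is the standard embedding.\newline
$\mathrm{(ii)}$\ $l=k+1$, the sets $f(M)$ and $\iota(\F P^2)$ have the same
convex hull, and there is an open embedding $\phi:\Omega\to M$ with
$f\circ\phi=\iota|_\Omega$. In particular, $M$ is diffeomorphic to a connected
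sum $\F P^2\#M'$.
\end{thm}

\begin{cor}\label{cor:analytic}
If in addition $f$ is real analytic, then $M=\F P^2$ and $f$ is projectively
equivalent to the standard embedding or to $\iota$.
\end{cor}

In the smooth category the summand $M'$ does occur.

\begin{thm}\label{thm:examples}
For all $a,b\ge1$, the manifold $a\,\C P^2\#b\,\overline{\C P^2}$ has a tight
substantial smooth embedding into $\E^7$.
\end{thm}

For tight polyhedral embeddings of simply connected $4$-manifolds, see
K\"uhnel \cite{Ku}. We do not determine all possible $M'$; for instance, we do
not decide whether $\C P^2\#\C P^2$ occurs.

The proof of Theorem \ref{thm:main} studies the supporting hyperplanes which
touch $M$ along $k$-dimensional loci. In Section 3 we show that they form,
locally, a manifold $\Sigma$, and that $l\ge k+1$. This part is close to the
analysis of top-sets in \cite{K80,Th}. In Section 4 we prove that the contact
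loci are pieces of quadrics, by comparing the degree and the order of vanishing
of the determinant of the second fundamental form of $\Sigma$. For
$4$-manifolds in $\E^7$ this count also allows cubic surfaces, and a global
argument is needed to exclude them.

In Section 5 we identify $\Sigma$ with a piece of a projective plane or of a
hyperplane section of it. The use of a family of quadrics here is analogous to
Zak's treatment of Severi varieties \cite{Zak}. Section 6 passes from this
local result to Theorems \ref{thm:three} and \ref{thm:main}, and the last
section contains the examples.

\section{Preliminaries}

All maps are of class $C^\infty$, and homology has coefficients in
$\mathbb Z_2$. Up to the end of the proof of Theorem \ref{thm:main}, $f$ is as
in that theorem, and we write $l=m+1$, so that $m\ge2$.

Let $V$ be the space of affine functions on $\E^{2k+l}$, regarded as functions
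on $M$. For $x\in M$, let $\hat x\in V^*$ be the evaluation at $x$, and put
$$
V_x=\{h\in V\mid h(x)=0,\ dh_x=0\}.
$$
Then $\dim V=2k+m+2$ and $\dim V_x=m+1$. The map $x\mapsto[\hat x]\in\PP V^*$
is $f$, viewed projectively. We write $Z(h)$ for the zero set of $h$ in $M$.

A nondegenerate critical point persists when $h$ is perturbed to a Morse
function in $V$. Hence tightness and Poincar\'e duality imply that
\begin{equation}\label{eq:index}
\text{nondegenerate critical points of elements of $V$ have index $0$, $k$ or $2k$.}
\end{equation}

\begin{lem}\label{lem:sub}
Let $h\in V$. The set $\{h<0\}$ is empty or connected, and its homology
vanishes in degrees $0<i<k$. If $h\in V_x$ and $\Hess_xh>0$, then $h>0$ on
$M\setminus\{x\}$.
\end{lem}
\begin{proof}
Take Morse functions $h_j\in V$ with regular value $0$ and
$h+2^{-j}<h_j<h+2^{1-j}$. The sets $\{h_j\le0\}$ exhaust $\{h<0\}$. By
(\ref{eq:index}) each of them is built from cells of dimensions $0,k,2k$.
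There is at most one $0$-cell, because $M$ is connected and $k\ge2$. This proves
the first assertion. For the second, apply it to $h-\varepsilon$ with small
$\varepsilon>0$.
\end{proof}

\begin{dfn}\rm
A point $x$ is {\it convex} if $\Hess_xh_0>0$ for some $h_0\in V_x$. The convex
points form a nonempty open set $U\subset M$.
\end{dfn}

At a convex point we use $\Hess_xh_0$ as the inner product of $T_xM$, and
identify Hessians with symmetric operators.

\begin{lem}[Kuiper \cite{K70}]\label{lem:cliff}
Let $x\in U$. Then $\Hess_x$ is injective on $V_x$, and its image has a basis
$I,P_1,\dots,P_m$ with $P_aP_b+P_bP_a=2\delta_{ab}I$. If $h\in V_x$ and
$\Hess_xh\ge0$, then $h\ge0$ on $M$.
\end{lem}
\begin{proof}
Lemma \ref{lem:sub} for $h+\varepsilon h_0$ gives the last assertion, and
hence injectivity. By (\ref{eq:index}) for the functions $h-th_0$, each
$\Hess_xh$ is scalar or has two eigenvalues of multiplicity $k$. So the
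traceless ones have scalar squares, and the relations follow by polarization.
\end{proof}

For $\eta\in\R^m$ put $P_\eta=\sum\eta_aP_a$. Let $C_x\subset V_x$ be the cone
of functions with Hessian $t(I-P_\eta)$, where $t>0$ and $|\eta|=1$. It is one
half of the light cone of a Lorentz form on $V_x$, and its elements are
nonnegative on $M$. For such a function $h$, the kernel $K_h$ of $\Hess_xh$ is
the $(+1)$-eigenspace of $P_\eta$ and has dimension $k$. The Clifford relations
show that an element of $V_x$ whose Hessian annihilates $K_h$ is a multiple of
$h$. If $h,h'\in C_x$ are not proportional, then $\Hess_x(h+h')>0$, and
therefore
\begin{equation}\label{eq:transv}
K_h\oplus K_{h'}=T_xM,\qquad Z(h)\cap Z(h')=\{x\}.
\end{equation}

We also need some standard algebra. Let $\mathcal H$ be the $(k+2)$-dimensional
space of Hermitian forms on $\F^2$, which is spanned by $|z|^2$, $|w|^2$ and the
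components of $z\bar w$. The fibres of the Hopf map are the unit spheres of the
{\it Hopf lines} $\{z=cw\}$, $c\in\F$, and $\{w=0\}$. The isometries preserving
$\mathcal H$ are transitive on the unit sphere of $\F^2$.

\begin{thm}[Hurwitz--Radon, see \cite{FKM}]\label{thm:HR}
Let $P_1,\dots,P_m$ be symmetric operators on $\R^{2k}$ satisfying the Clifford
relations, with $m\ge k\ge2$. Then $k\in\{2,4,8\}$ and $m\le k+1$. Under a
suitable isometry $\R^{2k}\cong\F^2$, the forms $Q_0(\zeta)=|\zeta|^2$ and
$Q_a(\zeta)=\langle P_a\zeta,\zeta\rangle$ are part of a basis
$Q_0,\dots,Q_{k+1}$ of $\mathcal H$ with $Q_0^2=Q_1^2+\dots+Q_{k+1}^2$.
\end{thm}

The last identity has the following consequence for a real subspace
$B\subset\F^2$:
\begin{equation}\label{eq:hopf}
\text{if $Q_0,\dots,Q_m$ are proportional on $B$, then $B$ lies in a Hopf line.}
\end{equation}

We give $\J$ the inner product $\mathrm{Re\,tr}\,XY$ and identify $\F P^2$ with
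the set of rays of nonnegative matrices of rank one. The point $(z,w)\in\F^2$
corresponds to the ray of $uu^*$, where $u=(1,z,w)^{\mathsf T}$. In this chart
the translates of Hopf lines are projective lines, and each projective line has
the form $\{p'\mid\langle p,p'\rangle=0\}$ for a unique {\it pole}
$p\in\F P^2$. The linear automorphisms of the cone of nonnegative matrices
preserve the rank, and they are transitive on the matrices of any given
signature (see \cite{FK}).

\section{Contact loci and the codimension}

The set $\mathcal C=\{(x,h)\mid x\in U,\ h\in C_x\}$ is a smooth hypersurface
of the vector bundle $\mathcal N=\{(x,h)\mid x\in U,\ h\in V_x\}$, and it has
dimension $2k+m$. Let $\pi:\mathcal C\to V$ be the projection. The next
argument is of the kind used by Warner \cite{W} for conjugate loci.

\begin{pro}\label{pro:rank}
The kernel of $d\pi$ at $(x,h)$ is $K_h\times\{0\}$. In particular, $\pi$ has
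constant rank $k+m$.
\end{pro}
\begin{proof}
A vector $(v,0)$ is tangent to $\mathcal N$ exactly when $v\in K_h$. We must
show that it is then tangent to $\mathcal C$. Since $(0,h_0)$ is transverse to
$\mathcal C$ in $\mathcal N$, there is a linear form $\mu$ on $K_h$ such that
$(v,\mu(v)h_0)$ is tangent to $\mathcal C$. Work in a chart of $M$. Along a
curve in $\mathcal C$ with this velocity the Hessians are nonnegative, so their
value on $w\in K_h$ has derivative zero at $(x,h)$:
$$
D^3h_x(v,w,w)+\mu(v)|w|^2=0 .
$$
Thus $\mu(v)\langle w,w'\rangle$ is symmetric in $v,w,w'\in K_h$. As $k\ge2$,
we can take $w=w'\ne0$ orthogonal to $v$, and we obtain $\mu(v)=0$.
\end{proof}

By the rank theorem, $\pi$ maps a small neighbourhood of $(x,h)$ onto a
$(k+m)$-dimensional submanifold $\Sigma\subset V$, which is a piece of a cone
and consists of nonnegative functions. We call it the {\it local dual} at
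$(x,h)$. The fibre of $\pi$ gives a $k$-dimensional submanifold of $Z(h)$
tangent to $K_h$. It coincides with $Z(h)$ near $x$, because $\Hess_xh$ has
rank $k$.

By Lemma \ref{lem:sub} we now have $h\in C_y$ for all $y\in Z(h)\cap U$. So the
component $S=S(x,h)$ of $Z(h)\cap U$ containing $x$ is a $k$-dimensional
submanifold, which we call the {\it contact locus}. The germ at $h$ of the local
dual at $(y,h)$ is locally constant in $y\in S$, and hence independent of $y$.

Let $E=E(x,h)\subset V^*$ be the annihilator of $T_h\Sigma$, so that
$\dim E=k+2$. For every $y\in Z(h)$, the function $\hat y|_\Sigma$ has a minimum
at $h$. Hence $\hat y\in E$. Differentiating twice along $S$, we find
\begin{equation}\label{eq:E}
E=\R\hat x\oplus d\hat x(K_h)\oplus\R\nu ,
\end{equation}
where $\nu(h')=\Hess_xh'(v,v)$ for $h'\in V_x$ and a unit vector $v\in K_h$.
Explicitly, if $h$ corresponds to $\eta$, then
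\begin{equation}\label{eq:nu}
\nu(h')=t+\langle\beta,\eta\rangle\qquad\text{when }h'\in V_x,\
\Hess_xh'=tI+P_\beta .
\end{equation}
In particular, the kernel of $\nu|_{V_x}$ is $T_hC_x$. The map
$y\mapsto[\hat y]$ immerses $S$ as a hypersurface $\hat S$ of $\PP E$. Its
second fundamental form is definite, since the points of $S$ are convex.

\begin{pro}\label{pro:codim}
We have $m\ge k$. Consequently $k\in\{2,4,8\}$ and $m\in\{k,k+1\}$.
\end{pro}
\begin{proof}
Fix $x\in U$. For $h\in C_x$, let $\mathcal I(h)$ be the image of
$H_k(\{h<\delta\})$ in $H_k(M)$, which does not depend on $\delta$ once
$\delta>0$ is small. If $h'$ is close to $h$, then
$\mathcal I(h')\subset\mathcal I(h)$. Choosing $h$ with $\dim\mathcal I(h)$
minimal and using $m\ge2$, we obtain nonproportional $h,h'\in C_x$ with
$\mathcal I(h)=\mathcal I(h')=:\mathcal I$. The function $g=h-h'$ has a
nondegenerate critical point of index $k$ at $x$.

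Let $D\subset S(x,h)$ be a small disc around $x$, and let $\varepsilon>0$ be
small. By (\ref{eq:transv}), $D\setminus\{x\}$ lies in $\{h<\varepsilon h'\}$.
By Lemma \ref{lem:sub}, $\partial D$ bounds in that set. This completes $D$ to a
cycle $c$ whose class lies in $\mathcal I$, and which lies in $\{g<0\}$ apart
from the point $x$. Interchanging $h$ and $h'$, we obtain a cycle $c'$. The two
cycles meet only at $x$, and transversely, so $c\cdot c'=1$.

Let $B$ be an open ball around $x$ in a Morse chart for $g$. Then
$\{g<0\}\cup B$ is a neighbourhood of $Z(h)$, and by excision $c$ generates
$H_k(\{g<0\}\cup B,\{g<0\})\cong\mathbb Z_2$. Hence every class in $\mathcal I$
is a multiple of $c$ plus a class carried by $\{g<0\}$. In the same way it is a
multiple of $c'$ plus a class carried by $\{g>0\}$. It follows that
$$
\alpha\cdot\alpha'=(\alpha\cdot c')(c\cdot\alpha')\qquad
(\alpha,\alpha'\in\mathcal I).
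$$
Taking $\alpha=c'$ and $\alpha'=c$ gives $c\cdot c=1$.

Since $H^i(M)=0$ for $0<i<k$, the $k$-th Wu class of $M$ equals the class $w_k$
of the normal bundle. So this class is nonzero on $\{h<\delta\}$. The Euclidean
gradient of $h$ is a nonzero constant vector which is normal to $M$ along
$Z(h)$. Its normal component therefore has no zero on $\{h<\delta\}$ for small
$\delta$. Thus $l-1\ge k$, and Theorem \ref{thm:HR} gives the rest.
\end{proof}

\section{Contact loci are quadrics}

Fix $(x,h)\in\mathcal C$, and let $\Sigma$, $S$ and $E$ be as above. Put
$T=T_h\Sigma/\R h$, a space of dimension $k+m-1$. For $e\in E$, the function
$e|_\Sigma$ is critical along the ray of $h$, and its Hessian defines a
symmetric bilinear form $q_e$ on $T$. The second fundamental form of $\Sigma$ is
$$
\sigma:S^2T\to E^*,\qquad\sigma(a,b)(e)=q_e(a,b).
$$
For $y\in S$ put $N_y=T_hC_y/\R h\subset T$, which has dimension $m-1$.

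\begin{lem}\label{lem:sff}
$\mathrm{(a)}$\ For $y\in S$, the form $q_{\hat y}$ is nonnegative with kernel
$N_y$.\newline
$\mathrm{(b)}$\ Some $q_e$ is positive definite.\newline
$\mathrm{(c)}$\ If $0\ne a\in N_y$, then $\sigma(a,a)$ is nonzero and defines
the tangent hyperplane of $\hat S$ at $y$. The map $e\mapsto q_e$ is
injective.\newline
$\mathrm{(d)}$\ The map $(y,a)\mapsto a$ from
$\{(y,a)\mid y\in S,\ 0\ne a\in N_y\}$ to $T$ is open.
\end{lem}
\begin{proof}
(a) The function $(h',y')\mapsto h'(y')$ is nonnegative on $\Sigma\times M$.
Hence for every $y\in Z(h)$ its Hessian at $(h,y)$ satisfies
\begin{equation}\label{eq:psd}
q_{\hat y}(a,a)+2\,da_y(v)+\Hess_yh(v,v)\ge0\qquad(a\in T_h\Sigma,\ v\in T_yM).
\end{equation}
For $y\in S$ this form vanishes on the tangent space of $\mathcal C$, which has
codimension $k$. As $\Hess_yh$ has rank $k$, that tangent space is the whole
kernel. Now put $v=0$.

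(b) A function which represents an element of every $N_y$ is critical along
$S$. Its Hessian at $x$ annihilates $K_h$, so it is a multiple of $h$. Thus a
finite sum of the forms $q_{\hat y}$ is definite.

(c) A curve in the light cone $C_y$ with velocity $a$ at $h$ has acceleration
$n\in V_y\setminus T_hC_y$, and $\sigma(a,a)=n|_E$. The first assertion follows
from (\ref{eq:E}) and (\ref{eq:nu}) at $y$. The tangent hyperplanes of a
hypersurface with definite second fundamental form span $E^*$. So $\sigma$ is
surjective, which is the second assertion.

(d) By (c), $a$ determines $y$ locally. So this is a locally injective map
between manifolds of the same dimension, and invariance of domain applies.
\end{proof}

\begin{pro}\label{pro:quadric}
The hypersurface $\hat S$ lies in a quadric of $\PP E$. If $k=m=2$, there is
moreover a plane $\Pi\subset T$ on which all the forms $q_e$ are proportional.
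\end{pro}

For the proof we put $\Delta(e)=\det q_e$. By Lemma \ref{lem:sff}, this is a
nonzero form of degree $k+m-1$ which vanishes to order at least $m-1$ along
$\hat S$.

\subsection{The case where $(k,m)\ne(2,2)$}

By Proposition \ref{pro:codim}, we have $\deg\Delta<3(m-1)$. The singular set of
the reduced hypersurface $\Delta=0$ has codimension at least two in $\PP E$.
So near each point of a dense open subset, $\hat S$ is the regular zero set of
one irreducible factor $s$ of $\Delta$, and the other factors do not vanish.
Then $s^{m-1}$ divides $\Delta$. Moreover $s$ is not linear, because $\hat S$ is
strictly convex. The bound on $\deg\Delta$ shows that $s$ is quadratic and that
there is only one such factor. By continuity it vanishes on all of $\hat S$.

\subsection{The case where $k=m=2$}

Here $\dim T=3$ and $\dim E=4$, and $O=\{N_y\mid y\in S\}$ is an open subset of
the projective plane $\PP T$. Call $[a]\in\PP T$ {\it regular} if
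$\sigma(a,\cdot):T\to E^*$ is injective. Equivalently,
$\epsilon(a)=\{e\in E\mid q_e(a,\cdot)=0\}$ is one-dimensional.

Let $y\in S$ and $N_y=[a]$, and take $n\in V_y$ with $n|_E=\sigma(a,a)$. For
$v\in T_yS$ put $\dot e=d\hat y(v)$. Differentiating $q_{\hat y}(a,\cdot)=0$
twice along a curve in $S$ gives
\begin{equation}\label{eq:schur}
\Hess_yn(v,v)=2q_{\hat y}(\dot a,\dot a),\qquad\text{where }\
q_{\hat y}(\dot a,\cdot)=-q_{\dot e}(a,\cdot).
\end{equation}
The left side is nonzero for $v\ne0$, since $n\notin T_hC_y$. So the covectors
$q_{\dot e}(a,\cdot)$ span the annihilator of $a$. Together with
$\sigma(a,a)\ne0$, this shows that $N_y$ is regular and
$\epsilon(a)=\R\hat y$.

\medskip
{\bf Claim 1}.\ There is a continuous injective map $W$ from the regular points
to the $3$-dimensional subspaces of $V$ such that $W(N_y)=V_y$ for $y\in S$.
It has the form $W(a)=\mathrm{span}\{h,a,n(a)\}$, where $n(a)$ is continuous
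and $n(a)|_E=\sigma(a,a)$.
\medskip

Choose a splitting $V=\R h\oplus T\oplus E^*$. The slice of $\Sigma$ by
$h+T+E^*$ is a graph
$$
u\mapsto h+u+\tfrac12\sigma(u,u)+\tfrac16\rho(u,u,u)+O(|u|^4)\qquad(u\in T).
$$
The slice of $C_y$ is a plane conic, given by a curve
$u=sa+\frac12s^2b+O(s^3)$. Its third derivative is a combination of the first
two, which are $a$ and $b+\sigma(a,a)$. Hence
$3\sigma(a,b)+\rho(a,a,a)\in\R\,\sigma(a,a)$. For regular $[a]$, let $G_a$ be
the least-squares left inverse of $\sigma(a,\cdot)$ for some fixed inner
product on $E^*$. Then
$n(a)=-\frac13G_a\rho(a,a,a)+\sigma(a,a)$ has the required properties. The map
$W$ is injective because $W(a)\cap T_h\Sigma=\mathrm{span}\{h,a\}$.

\medskip
{\bf Claim 2}.\ If $[a]$ is a regular boundary point of $O$, then $W(a)=V_y$
for some $y\in Z(h)$ such that $q_{\hat y}$ has rank one.
\medskip

Choose $y_j\in S$ with $N_{y_j}\to[a]$. By compactness we may assume that
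$y_j\to y\in Z(h)$ and that $T_{y_j}S$ converges to a plane
$K\subset\ker\Hess_yh$. Then $V_y=W(a)$ and $\epsilon(a)=\R\hat y$. The rank of
$q_{\hat y}$ is one or two. Suppose that it is two.

By (\ref{eq:psd}), the kernel of $\Hess_yh$ is annihilated by the differentials
at $y$ of all elements of $T_h\Sigma$. These differentials form a space of
dimension $\dim T_h\Sigma-\dim(T_h\Sigma\cap V_y)=2$. Hence
$\ker\Hess_yh=K$. Since the rank of $q_{\hat y_j}$ does not drop in the limit,
(\ref{eq:schur}) remains valid at $y$ for $n=n(a)$ and $v\in K$. For $v\ne0$ we
have $\dot e\in E\setminus\R\hat y$, so $q_{\dot e}(a,\cdot)\ne0$. Thus
$\Hess_yn$ is positive on $K$, and $\Hess_y(n+th)>0$ for large $t$. Therefore
$y\in U$, so $y\in S$ and $[a]=N_y\in O$. This contradicts the openness of $O$,
and Claim 2 follows.

\medskip
Now $\mathcal P=\ker\sigma\subset S^2T$ is a pencil of quadratic forms on $T^*$,
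and the forms $q_e$ make up its annihilator. The nonregular points $[a]$ are
the real linear factors of the nonzero members of $\mathcal P$. The forms $q_e$
of rank one are the forms $\pm\lambda^2$, where $\lambda\ne0$ is a common zero
of $\mathcal P$. By Lemma \ref{lem:sff}(b), no member of $\mathcal P$ is
definite. A pencil of real quadratic forms in at least three variables which
has no definite member has a nontrivial common zero \cite{Ca}. So $q_{e_0}=
\lambda^2\ne0$ for some $e_0$.

Suppose that $\mathcal P$ has a nondegenerate member. Then there are only
finitely many nonregular points, and finitely many $[e]$ with $q_e$ of rank one.
Since $f$ has finite fibres, the two claims show that $\partial O$ is finite.
Hence $\PP T\setminus O$ is finite. But a regular point $[a]$ of the line
$\lambda=0$ has $\epsilon(a)=\R e_0$, so it is not in $O$ by Lemma
\ref{lem:sff}(a). This is a contradiction.

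Thus all members of $\mathcal P$ are degenerate. A pencil of degenerate conics
has a common line or a common singular point. In the first case
$\mathcal P=a_0\cdot\Pi'$ for a plane $\Pi'\subset T$. Since some $q_e$ is
definite, we have $T=\R a_0\oplus\Pi'$, and every $q_e$ is block diagonal. Then
$O\subset\{[a_0]\}\cup\PP\Pi'$, which is impossible. Hence
$\mathcal P\subset S^2\Pi$ for a plane $\Pi\subset T$. This means that
$q_e|_\Pi=t(e)g$ for a linear form $t$ and a fixed definite form $g$. In
particular $t$ divides $\Delta$. By Lemma \ref{lem:sff}(a), $t$ does not vanish
on $\hat S$, so $\hat S$ lies in the quadric $\Delta/t=0$. This completes the
proof of Proposition \ref{pro:quadric}. \hfill\qed

\begin{cor}\label{cor:dual}
The vector $\nu$ in $(\ref{eq:E})$ and $(\ref{eq:nu})$ can be chosen so that
$$
\bigl|dh'_x|_{K_h}\bigr|^2=2\,h'(x)\,\nu(h')\qquad
\text{for all }y\in S\text{ and }h'\in V_y .
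$$
\end{cor}
\begin{proof}
The quadric containing $\hat S$ is nondegenerate, because $\hat S$ has definite
second fundamental form. Write the elements of $E$ as
$\alpha\hat x+d\hat x(v)+\gamma\nu$. Along $\hat S$ we have
$2\alpha\gamma=|v|^2+O(|v|^3)$. So, after adding to $\nu$ an element of
$\R\hat x\oplus d\hat x(K_h)$, the quadric is $|v|^2=2\alpha\gamma$. The
functional $h'|_E$ is zero or tangent to it, and hence satisfies the equation
of the dual quadric.
\end{proof}

\section{Local rigidity at convex points}

\begin{pro}\label{pro:local}
For each $y_0\in U$ there are a surjective linear map $\Lambda:\J\to V^*$ and a
diffeomorphism $p$ from a neighbourhood of $y_0$ onto an open subset of
$\F P^2$ such that $\Lambda(p(y))$ is a nonzero multiple of $\hat y$.
In particular, $f$ maps a neighbourhood of $y_0$ onto a real analytic
submanifold.
\end{pro}
\begin{proof}
{\bf Step 1: equations for a local dual.}
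Take nonproportional $h_1,h_2\in C_{y_0}$. Their contact loci meet transversely
at $y_0$. So there are neighbourhoods $\mathcal C_i$ of $(y_0,h_i)$ in
$\mathcal C$ such that the contact locus of any point of $\mathcal C_1$ meets
that of any point of $\mathcal C_2$. Fix a point $x$ in the projection of
$\mathcal C_2$ with $h_1(x)>0$. Shrink $\mathcal C_1$ so that
$\Sigma=\pi(\mathcal C_1)$ is a connected local dual on which $h(x)>0$.

Use Lemma \ref{lem:cliff} and Theorem \ref{thm:HR} at $x$ to identify $T_xM$
with $\F^2$. For $h\in V$, put $t=h(x)$, and let $\zeta=(z,w)$ be the gradient
of $h$ at $x$. We apply Corollary \ref{cor:dual} to the points of $\mathcal C_2$
over $x$. For all $\eta$ in an open subset of $S^{m-1}$, it gives
$\nu_\eta\in V^*$ with
$$
|\zeta|^2+\langle P_\eta\zeta,\zeta\rangle=4t\,\nu_\eta(h)\qquad(h\in\Sigma).
$$
Choose $m+1$ affinely independent values of $\eta$. By (\ref{eq:nu}), the
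corresponding $\nu_\eta$ restrict to a basis of $V_x^*$. Taking linear
combinations, we obtain linear coordinates $(t,\zeta,\xi_0,\dots,\xi_m)$ on $V$
such that
\begin{equation}\label{eq:veronese}
t\,\xi_a=Q_a(\zeta)\quad\text{on }\Sigma\qquad(0\le a\le m).
\end{equation}
Define $\chi:\Sigma\to\J$ by $\chi(h)=t^{-1}uu^*$, where
$u=(t,z,w)^{\mathsf T}$. By (\ref{eq:veronese}) there is a linear map
$L:\J\to V$ with $L\circ\chi=\mathrm{id}_\Sigma$. We may take $\mathcal C_1$ and
$\Sigma$ invariant under positive scaling, and work in the slice $t=1$.

{\bf Step 2: the cones $C_y$ lie over lines.}
Let $(y,h)\in\mathcal C_1$. On $V_y$, the quadratic forms $Q_a(\zeta)-t\xi_a$
vanish on an open piece of the light cone, so they are multiples of the Lorentz
form. Hence $Q_0,\dots,Q_m$ are proportional on $\zeta(V_y\cap\{t=0\})$. By
(\ref{eq:hopf}), $\zeta$ maps the slice of $C_y$ into a translate $\ell$ of a
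Hopf line. This line depends smoothly on $(y,h)$, since it is determined by a
point and a tangent direction. On $\ell$, each Hermitian form is a multiple of
$|\zeta|^2$ plus an affine function. As $|\zeta|^2=\xi_0$ on the slice, $\chi$
agrees on $C_y$ near $h$ with a linear map $V_y\to\J$.

{\bf Step 3: $\chi$ is the restriction of an injective linear map $V\to\J$.}
If $m=k+1$, then $L$ is an isomorphism and this is clear. Let $m=k$. Then
$\zeta$ maps the slice of $\Sigma$ onto a real hypersurface $X\subset\F^2$. Fix
$h$ in the slice, identify $T$ with the tangent space of $X$, and let $b$ be the
second fundamental form of $X$. The space of the forms $q_e$ is spanned by $b$
and $Q_0|_T,\dots,Q_m|_T$. We claim that
\begin{equation}\label{eq:b}
b\in\mathcal H|_T .
\end{equation}
To prove this we may assume that $T=\F\oplus\mathrm{Im}\,\F$.

If $k=2$, the plane $\Pi$ of Proposition \ref{pro:quadric} is a complex line by
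(\ref{eq:hopf}), so it is $\C\oplus0$. Thus $b$ is a multiple of $|z|^2$ on
$\C\oplus0$, and this is equivalent to (\ref{eq:b}).

Let $k=4$ or $8$. By Step 2, $N_y$ lies in a Hopf line whenever
$(y,h)\in\mathcal C_1$. Since $\dim N_y=k-1$, it is the intersection of that line
with $T$, unless the line is $\F\oplus0$. By Lemma \ref{lem:sff}(c), $b$ is a
multiple of $|\zeta|^2$ on $N_y$. By Lemma \ref{lem:sff}(d), therefore,
$$
b\bigl((cw,w)\bigr)=\lambda(c)\,|w|^2\qquad(w\in\mathrm{Im}\,\F)
$$
for all $c$ in an open subset of $\F$. This is a polynomial condition, so it
holds for all $c$. Write $b=b_2(z)+b_1(z,w)+b_0(w)$ and compare degrees in $c$.
We find that $b_0$ is a multiple of $|w|^2$. Putting $c=z\bar w/|w|^2$, we find
that $b_1$ is a linear function of $z\bar w$. Finally, $b_2(z)/|z|^2$ is
constant on each hyperplane $c\,\mathrm{Im}\,\F$. These hyperplanes cover $\F$,
and any two of them meet nontrivially because $k>2$. So $b_2$ is a multiple of
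$|z|^2$, and (\ref{eq:b}) is proved.

Let $\mathcal O_h\subset\J$ be the span of the derivatives of order at most two
of $\chi$ at $h$. By (\ref{eq:b}),
$$
\dim\mathcal O_h\le(k+m)+\dim\mathcal H=\dim V .
$$
On the other hand $L(\mathcal O_h)=V$, because $\sigma$ is surjective. So $L$
maps $\mathcal O_h$ isomorphically onto $V$, and the spaces $\mathcal O_h$ form
a smooth bundle over $\Sigma$.

The third derivative of $\chi$ modulo $\mathcal O_h$ is a well-defined cubic
form on $T$. By Step 2, $\chi$ maps $C_y$ near $h$ onto a piece of a light cone
in a linear subspace. That subspace is spanned by the derivatives of order at
most two, so it lies in $\mathcal O_h$. Hence the cubic form vanishes on $N_y$
for all $y$ with $(y,h)\in\mathcal C_1$, and by Lemma \ref{lem:sff}(d) it is
zero. Thus the derivatives of sections of the bundle are again sections, and
$\mathcal O_h$ is a fixed subspace $\mathcal O$. It follows that
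$\chi=(L|_{\mathcal O})^{-1}$ on $\Sigma$.

{\bf Step 4: conclusion.}
Let $\Lambda:\J\to V^*$ be the adjoint of $\chi$. For $y$ near $y_0$, choose
$(y,h_y)\in\mathcal C_1$ smoothly, and let $p(y)$ be the pole of the line $\ell$
of Step 2. The functional $e=\Lambda(p(y))$ is nonnegative on $\Sigma$, and it
vanishes on $C_y$ near $h_y$. Hence $e\in E(y,h)$ for all $h\in C_y$ near $h_y$.
By (\ref{eq:transv}), (\ref{eq:E}) and (\ref{eq:nu}), these spaces intersect in
$\R\hat y$. Moreover $e\ne0$, since the slice of $\Sigma$ has dimension
$k+m-1>k$ and so does not lie over a line. Finally, $p$ is a local
diffeomorphism because $f$ is an immersion.
\end{proof}

\section{Global rigidity and total absolute curvature three}

We now prove Theorem \ref{thm:main}. Take $\Lambda$ from Proposition
\ref{pro:local} at one convex point, and write $\ker\Lambda=\R A$. Then $A=0$
if $m=k+1$, and $A\ne0$ if $m=k$. We identify $V$ with $A^\perp\subset\J$.

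For $p\in\F P^2$, let $\J_p$ be the normal space at $p$ of the cone over
$\F P^2$, and let $A_p$ be the component of $A$ in $\J_p$. For
$p=\mathrm{diag}(1,0,0)$, the space $\J_p$ is the lower right $2\times2$ block,
and the Hessian of $\langle Y,\cdot\rangle$ for $Y\in\J_p$ is twice the
Hermitian form defined by $Y$. The same description holds at every $p$ by
homogeneity.

Let $\Omega_A\subset\F P^2$ be the set of points at which
$p\mapsto[\Lambda p]$ is defined, is an immersion, and is convex. It is not
empty, and $\Omega_0=\F P^2$. If $A\ne0$, then $p\in\Omega_A$ means that
$A_p\ne0$ and that $A_p$ is orthogonal to a positive definite element of $\J_p$.
Equivalently,
$$
\det A_p=\langle A^\#,p\rangle<0,
$$
where $A^\#$ is the adjugate of $A$. So $A$ has eigenvalues of both signs.
Composing $\Lambda$ with an automorphism of the nonnegative cone, we are left
with three cases:
$$
\begin{array}{ll}
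A=0,&\Omega_A=\F P^2;\\
A=\mathrm{diag}(1,1,-2),&\Omega_A=\Omega;\\
A=\mathrm{diag}(0,1,-1),&\Omega_A=\{p_{11}\ne0\}=\F^2.
\end{array}
$$
In each case $\Omega_A$ is simply connected, and $p\mapsto[\Lambda p]$ is
injective on it. In the second case this map embeds all of $\F P^2$, since the
determinant vanishes on all secants and tangent spaces of the cone.

\begin{lem}\label{lem:cont}
There is an open embedding $\phi:\Omega_A\to M$ with
$[\widehat{\phi(p)}]=[\Lambda p]$.
\end{lem}
\begin{proof}
Let $\mathcal G\subset\Omega_A\times M$ be the set of pairs $(p,y)$ at which the
two immersions into $\PP V^*$ have the same germ of image. It is nonempty, and
$\mathcal G\to\Omega_A$ is a local homeomorphism.

Let $(p,y)\in\Omega_A\times M$ be a limit of points of $\mathcal G$. The two
images have the same $2$-jet there, so $y$ is convex. By Proposition
\ref{pro:local}, both images are analytic graphs over a ball in the common
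tangent space. They agree on an open subset, and hence everywhere. So
$\mathcal G$ is closed. As $M$ is compact, $\mathcal G\to\Omega_A$ is a
covering, and a section of it gives $\phi$.
\end{proof}

\subsection{The case where $A$ has rank two}

We show that this case does not occur. In the chart $\F^2$, and up to a common
nonvanishing factor, $V$ is spanned by the affine functions, $|z|^2+|w|^2$ and
the components of $z\bar w$. For a unit $u\in\F$ put $y_s=\phi(su,su)$. As
$s\to\infty$, the point $[\hat y_s]$ tends to a limit which does not depend on
$u$. The space $V_{y_s}$ is spanned by $|z-w|^2$ and the components of
$$
(z-su)\overline{(w-su)}=z\bar w-s(z\bar u+u\bar w)+s^2 .
$$
It therefore converges to the span of $|z-w|^2$, $1$ and the components of
$\mathrm{Im}\,((z-w)\bar u)$. This limit determines $u$ up to sign. Since
$k\ge2$, we obtain infinitely many distinct spaces $V_y$ with $y$ in one fibre
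of $f$. But the fibres of $f$ are finite.

\subsection{The case where $A=0$ or $A$ has rank three}

Changing the sign of $\Lambda$ if necessary, we may assume that $\Lambda p$ is a
positive multiple of $\widehat{\phi(p)}$. Let $\mathcal K\subset V$ be the cone
of functions which are nonnegative on $M$. Let $\mathcal K_0\subset V=A^\perp$
be the cone of nonnegative matrices; the identity matrix is an interior point.

The matrices of rank at most one form a set of dimension $2k+1$, so those of
rank two are dense in $\partial\mathcal K_0$. Each of the latter is a positive
definite element of some $\J_p$, and then $p\in\Omega_A$. As a function on $M$,
it has a nondegenerate minimum with value $0$ at $\phi(p)$. By Lemma
\ref{lem:sub} it belongs to $\partial\mathcal K$. Hence
$\partial\mathcal K_0\subset\partial\mathcal K$, and convexity gives
$\mathcal K_0=\mathcal K$.

The dual cones are the cones over the convex hull of $f(M)$ and over that of
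the model, which is the standard embedding if $A=0$ and is $\iota$ otherwise.
So the projective transformation defined by $\Lambda$ identifies the two convex
hulls. If $A=0$, then $\phi$ is a diffeomorphism onto $M$, and we have (i).
Otherwise we have (ii). The connected sum decomposition comes from the subset
$\{p_{33}\le1/2\}$ of $\Omega$, which is $\F P^2$ minus an open ball. This
proves Theorem \ref{thm:main}. \hfill\qed

\begin{proof}[Proof of Corollary \ref{cor:analytic}]
When $f$ is analytic, the proof of Lemma \ref{lem:cont} does not need
convexity. It applies with $\F P^2$ in place of $\Omega$, and gives a
diffeomorphism $\phi:\F P^2\to M$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:three}}

We use two results from differential topology.

\begin{thm}[Eells--Kuiper \cite{EK}]\label{thm:EK}
Let $M$ be a closed connected manifold with a Morse function which has exactly
three critical points. Then $M=\R P^2$, or $M$ is simply connected and has the
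integral cohomology ring of $\C P^2$, $\mathbb HP^2$ or $\mathbb OP^2$.
\end{thm}

\begin{thm}[Kramer--Stolz {\cite[Theorem A]{KS}}]\label{thm:KS}
Let $M$ be a closed simply connected manifold of dimension $2k\ne4$ whose total
integral homology is $\mathbb Z^3$. Then the connected sum of $M$ with any
homotopy sphere is diffeomorphic to $M$.
\end{thm}

The standard embeddings have $\tau=3$. Conversely, let $\tau(f)=3$, where $f$
is substantial and $M$ is not homeomorphic to a sphere. By Reeb's theorem every
Morse function on $M$ has at least three critical points. So almost every height
function has exactly three, Theorem \ref{thm:EK} applies, and $f$ is tight.
Write $\dim M=2k$.

For $k=1$ there is nothing more to prove. For $k=2$, the $2$-handle is attached
along a knot with an integral surgery yielding $S^3$. This is the unknot with
framing $\pm1$ by \cite{GL}, and then $M$ is diffeomorphic to $\C P^2$ by Cerf's
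theorem $\Gamma_4=0$ \cite{Ce}.

Let $k=4$ or $8$. The generator of $H^k(M)$ has nonzero square, so the normal
class $w_k$ is nonzero and $l\ge k\ge3$. By Theorem \ref{thm:main}, $M$ is
diffeomorphic to $\F P^2\#M'$. The manifold $M'$ is simply connected and has the
homology of a sphere. By Theorem \ref{thm:KS}, $M$ is diffeomorphic to $\F P^2$.
\hfill\qed

\section{Tight blow-ups of the embedding $\iota$}

It remains to prove Theorem \ref{thm:examples}. An embedding of a closed
connected $4$-manifold which satisfies (\ref{eq:index}) with $k=2$ is tight,
since all indices are even. Let $Q:\C^2\to\R^3$ be the Hopf map
$Q(z,w)=(|z|^2-|w|^2,2z\bar w)$.

\begin{dfn}\rm
A point of an oriented submanifold $M^4\subset\E^7$ is a {\it Hopf point} if, in
suitable affine coordinates centred there, $M$ is the graph of a map
$Q(u)+O(|u|^3)$. It is {\it positive} or {\it negative} according as the
orientation of $M$ agrees with that of $\C^2$ or not.
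\end{dfn}

For the embedding $\iota$, every point with $p_{33}>2/3$ is a positive Hopf
point. Indeed, $A_p$ is definite there. After a complex linear change of
coordinates, the Hermitian forms orthogonal to it become the traceless ones.

\begin{lem}\label{lem:blow}
Let $M^4\subset\E^7$ satisfy $(\ref{eq:index})$, and let $x$ be a positive Hopf
point. Then $M$ can be changed in an arbitrarily small neighbourhood of $x$ into
an embedded $M\#\overline{\C P^2}$ which satisfies $(\ref{eq:index})$ and has
infinitely many negative Hopf points.
\end{lem}
\begin{proof}
All nonzero components $\langle\xi,Q\rangle$ are nondegenerate of index two, and
this is an open condition on Hessians. So we may cut off the term $O(|u|^3)$ and
assume that $M$ is the graph of $Q$ over a small ball $|u|<r_0$. Let
$\gamma\ge0$ be a function which equals $1$ near $0$ and vanishes for
$r\ge r_0/2$. For small $\varepsilon>0$, the function
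$\psi(r)=r^2+\varepsilon\gamma(r)$ satisfies
\begin{equation}\label{eq:psi}
\psi''>0,\qquad0<r\psi'<4\psi\qquad(r>0).
\end{equation}
Replace the graph of $Q$ by the closure of the graph of
$F(u)=\psi(|u|)Q(u)/|u|^2$.

In the chart $u=(z,zv)$ of the blow-up of $\C^2$ at the origin, the new
submanifold is given near $z=0$ by
$$
\Bigl(z,\ zv,\ \Bigl(\frac{\varepsilon}{1+|v|^2}+|z|^2\Bigr)
(1-|v|^2,\,2\bar v)\Bigr).
$$
This formula and $U(2)$-equivariance show that it is a smoothly embedded
blow-up. Up to terms of order three at $z=v=0$, the formula reads
$$
(z,\ zv,\ \varepsilon+|z|^2-2\varepsilon|v|^2,\ 2\varepsilon\bar v).
$$
So this is a Hopf point for the coordinates $(z,\sqrt{2\varepsilon}\,\bar v)$,
and it is negative. By equivariance the same holds at every point of the
exceptional sphere.

A violation of (\ref{eq:index}) would persist at nearby points. It is therefore
enough to examine the Hessians of the functions $\langle\xi,F\rangle$ on a dense
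set. By equivariance we need only consider
$$
G=\psi(r)\cos2\alpha,\qquad\text{where }|z|=r\cos\alpha\ne0,\
|w|=r\sin\alpha\ne0 .
$$
In the angular directions of $z$ and of $w$, the Hessian of $G$ has the
eigenvalues
$$
r^{-2}\bigl(\pm2\psi+(r\psi'-2\psi)\cos2\alpha\bigr).
$$
By (\ref{eq:psi}) they have opposite signs. The remaining $2\times2$ block, in
the polar frame of $(r,\alpha)$, has the diagonal entries
$$
\psi''\cos2\alpha\qquad\text{and}\qquad r^{-2}(r\psi'-4\psi)\cos2\alpha .
$$
By (\ref{eq:psi}) its determinant is nonpositive. Hence the Hessian of $G$ has
index two whenever it is nondegenerate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
Apply Lemma \ref{lem:blow} at $b$ positive Hopf points of $\iota(\C P^2)$. Then
apply it, with the orientation reversed, at $a-1$ of the new negative Hopf
points. The result is a tight embedding of
$a\,\C P^2\#b\,\overline{\C P^2}$. It contains $\iota(\Omega)$, so it is
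substantial.
\end{proof}

\end{document}
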